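\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\title[Stationary measures in positive characteristic]{Stationary measures on homogeneous spaces in positive characteristic}
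\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the stationary measures of Zariski-dense random walks on homogeneous spaces of simple groups over a local field of very good positive characteristic. If the walk is unbounded and is not defined over a closed subfield, an ergodic stationary measure is either the Haar measure or is carried by a finite orbit. This extends the theorem of Benoist and Quint to a setting where Ratner's theorems are not available. The proof is a dimensional bootstrap, in which the discretized projection theorem is replaced by a rigidity property of the blow-ups of the measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a locally compact group acting on a space $X$, and let $\mu$ be a probability measure on $G$. A probability measure $\nu$ on $X$ is called \emph{$\mu$-stationary} if
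\[
\nu=\int_G g\nu\dd\mu(g),
\]
and \emph{ergodic} if it is extremal among such measures. We write $\Gamma_\mu$ for the group generated by the support of $\mu$.

Benoist and Quint \cite{BQ1} determined these measures when $G$ is a real simple Lie group, $X$ is the quotient of $G$ by a lattice, $\mu$ is compactly supported and $\Gamma_\mu$ is Zariski-dense. The only ergodic ones are the Haar measure and the uniform measures on finite orbits. They later treated $p$-adic groups \cite{BQ2,BQ3}. Over local fields of positive characteristic the problem has, to our knowledge, remained open. The proof of Benoist and Quint appeals to Ratner's theorems, which are known there only in special cases. The recent proof of B\'enard and He \cite{BH25} avoids them, but it rests on Bourgain's projection theorem, which is false over such fields.

Let $k$ be a local field of characteristic $p>0$. Let $\bG$ be a connected, simply connected, absolutely almost simple $k$-group, and set $G=\bG(k)$. We assume throughout that $p$ is \emph{very good} for $\bG$ (\S\ref{notation}). For $\bG=\SL_d$ this means $p\nmid d$. We call a subgroup $\Gamma\subseteq G$ \emph{full} if it is unbounded, Zariski-dense, and the traces $\tr\Ad(\gamma)$, $\gamma\in\Gamma$, do not all lie in a proper closed subfield of $k$.

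\begin{thmx}[Classification of stationary measures]\label{thA}
Let $\Lambda\subseteq G$ be a discrete subgroup and $X=G/\Lambda$. Let $\mu$ be a probability measure on $G$ such that $\int\log\|g\|\dd\mu(g)<\infty$ and $\Gamma_\mu$ is full. Then every ergodic $\mu$-stationary probability measure on $X$ is either $G$-invariant or uniform on a finite $\Gamma_\mu$-orbit.
\end{thmx}

The condition on traces, familiar from the work of Pink \cite{Pink}, cannot be dropped. Take $p$ odd, $k=\F_p((T^{-1}))$, $k_0=\F_p((T^{-2}))$ and $\Lambda=\SL_2(\F_p[T])$. The group $\SL_2(k_0)$ is unbounded and Zariski-dense in $\SL_2(k)$, and its orbit through the base point carries an invariant probability measure which is neither atomic nor Haar. On the other hand, the matrices
\[
u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0\\T&1\end{pmatrix}
\]
generate a Zariski-dense subgroup of infinite index in $\Lambda$. It is full, because $4\tr\Ad(uv)-\tr\Ad(u^2v)=8T+9$.

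We briefly review earlier work. In characteristic zero, the classification was extended by Eskin--Lindenstrauss \cite{EL} and B\'enard--de Saxc\'e \cite{BS}, in particular to walks with a finite first moment. Effective versions were obtained by Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} on tori, and by B\'enard--He \cite{BH24,BH25} for simple Lie groups. In positive characteristic, the known rigidity theorems require invariance under a large algebraic group. They concern horospherical groups (Mohammadi \cite{Mo}), their joinings (Einsiedler--Mohammadi \cite{EMo}), semisimple groups in large characteristic (Einsiedler--Ghosh \cite{EG}), and higher rank diagonal groups under an entropy assumption (Einsiedler--Lindenstrauss--Mohammadi \cite{ELM}). Such results give information when $\Gamma_\mu$ is a lattice. For discrete groups of infinite covolume, such as the one above, we know of no previous classification, even of the invariant measures and even for $\SL_2$.

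\medskip
\noindent\emph{Other related topics.} Parallel questions for random diffeomorphisms are studied in \cite{BRH,BEFR,BZ}.

\medskip
Theorem \ref{thA} has the expected consequences for individual orbits. We denote by $m_X$ the $G$-invariant probability measure on $X$.

\begin{thmx}[Orbit closures and equidistribution]\label{thB}
Assume that $X=G/\Lambda$ is compact, or that $X=\SL_d(\F_q((T^{-1})))/\SL_d(\F_q[T])$ with $p\nmid d$. Let $\Gamma\subseteq G$ be full.
\begin{itemize}
\item[(i)] Every closed $\Gamma$-invariant subset of $X$ is finite or equal to $X$.
\item[(ii)] The uniform measures on any sequence of distinct finite $\Gamma$-orbits converge to $m_X$.
\item[(iii)] Suppose $\Gamma=\Gamma_\mu$ with $\mu$ compactly supported, and $\Gamma x$ is infinite. If $g_1,g_2,\dots$ are independent with law $\mu$, then almost surely
\[
\frac1M\sum_{i=1}^{M}\delta_{g_i\cdots g_1x}\longrightarrow m_X.
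\]
\end{itemize}
\end{thmx}

The first step toward Theorem \ref{thA} is that stationary measures are invariant, a property Furstenberg named \emph{stiffness}. It requires no condition on traces.

\begin{thmx}[Stiffness]\label{thC}
Let $\Lambda\subseteq G$ be discrete. If $\int\log\|g\|\dd\mu(g)<\infty$ and $\Gamma_\mu$ is Zariski-dense, then every $\mu$-stationary probability measure on $G/\Lambda$ is $\Gamma_\mu$-invariant.
\end{thmx}

Our strategy is taken from B\'enard--He--Zhang \cite{BHZ}, who build on \cite{BH24}. They observe that the preimage of a small ball under the walk is a distorted box. They cut this box into slabs by submodularity, and estimate each slab by a projection theorem. This \emph{multislicing} raises a positive dimension to nearly full dimension, from which equidistribution follows. In our setting the projection theorem is missing: if $A$ is the ring of integers of a proper infinite closed subfield, then $A$ has positive dimension, yet $A+cA=A$ for all $c\in A$. In compensation, boxes are groups, so that submodularity holds without error terms. We therefore record the fine structure of $\nu$ by a function $F$, which assigns to each box in the Lie algebra the entropy of $\nu$ along very small copies of that box.

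Multislicing, applied to $F$, proves Theorem \ref{thC}. The projection estimate needed here is a counterpart of the subcritical theorem of \cite{BH25}. We get it from the uniqueness of a maximal destabilizing subspace, as in Harder--Narasimhan theory. Deducing invariance from an entropy balance is in the spirit of Ledrappier \cite{Led}.

The proof of Theorem \ref{thA} then has three steps. First, a non-atomic invariant measure has positive dimension. As in \cite{BQ1}, this is because the walk separates nearby points. Second, a typical blow-up of the measure is a Dirac mass or a Haar measure. This is the bootstrap. Blow-up distributions come from Furstenberg \cite{Fur} and Hochman--Shmerkin \cite{HS}, and Wu \cite{Wu} used them to prove rigid projection theorems. We show that blow-ups are product measures in many coordinate systems, by a variant of the product lemma of Einsiedler--Katok \cite{EK}. As in the Darmois--Skitovich theorem, this forces invariance under translations. Third, we pass from the blow-ups to the measure itself.

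The method gives no rate of convergence. We do not treat small characteristics, nor do we classify invariant measures for groups defined over a subfield. The restriction on $\Lambda$ in Theorem \ref{thB} serves only to rule out escape of mass.

\medskip
\noindent{\bf Structure of the paper.} Section \ref{sec-prelim} introduces blow-ups and the function $F$. Section \ref{sec-stiff} proves Theorem \ref{thC}. Sections \ref{sec-pos}, \ref{sec-boot} and \ref{sec-haar} carry out the three steps and prove Theorem \ref{thA}. Section \ref{sec-equi} proves Theorem \ref{thB}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and conventions}\label{notation}\

\medskip
\noindent{\bf The field.} Let $\cO$ be the ring of integers of $k$, $t$ a uniformizer, and $q$ the order of the residue field, so that $|t|=q^{-1}$. Logarithms and entropies are in base $q$. A \emph{box} is a compact open $\cO$-submodule of a finite-dimensional $k$-vector space.

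\medskip
\noindent{\bf The group.} The prime $p$ is very good if $p\nmid l+1$ in type $A_l$, $p\neq2$ in types $B,C,D$, $p>3$ in types $G_2,F_4,E_6,E_7$, and $p>5$ in type $E_8$. Fix a $k$-embedding of $\bG$ in a special linear group, and let $\|g\|\geq1$ be the operator norm for the sup norm. Let $V$ be the Lie algebra of $G$ and $n=\dim V$. We write $gv$ for $\Ad(g)v$. Fix a box $L_0\subseteq V$, and the norm on $V$ whose unit ball is $L_0$.

In very good characteristic, $V$ is an absolutely irreducible $\bG$-module, whose highest weight is the highest root \cite{Hiss}. So a Zariski-dense subgroup, and each of its finite index subgroups, acts absolutely irreducibly on $V$.

\medskip
\noindent{\bf The chart.} There is a morphism $\ell:\bG\to V$ with $\ell(1)=0$, whose differential at $1$ is the identity, and such that $\ell(ghg^{-1})=g\ell(h)$; see \cite[\S9.3]{BR}. For $\SL_d$ one takes $\ell(h)=h-d^{-1}\tr h$. These conditions are affine-linear in $\ell$, so $\ell$ may be chosen over $k$. Let $\Psi$ be its local analytic inverse, defined on a box in $V$. For small $v,w$,
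\[
\Psi(v)\Psi(w)=\Psi\bigl(v+w+O(\|v\|\|w\|)\bigr),\qquad \Psi(v)^{-1}=\Psi\bigl(-v+O(\|v\|^2)\bigr).
\]
Set $K_j(L)=\Psi(t^jL)$. Given boxes $L'\subseteq L$ and $g\in G$, for all large $j$ the set $K_j(L)$ is a compact open subgroup, and for $v\in L$,
\begin{equation}\label{chart}
K_j(L')\Psi(t^jv)=\Psi\bigl(t^j(v+L')\bigr),\qquad gK_j(L)g^{-1}=K_j(gL).
\end{equation}
We write $K_j=K_j(L_0)$, and fix $j_0$ such that $K_j$ is a group for $j\geq j_0$.

\medskip
\noindent{\bf The space.} From now on $\Lambda$ is a discrete subgroup and $X=G/\Lambda$. For a compact open subgroup $K$, let $\cQ_K$ be the countable partition of $X$ into $K$-orbits. We abbreviate $\cQ_j(L)=\cQ_{K_j(L)}$ and $\cQ_j=\cQ_{K_j}$.

\subsection{Full subgroups}

\begin{lemma}\label{fg}
A full subgroup $\Gamma$ contains an element $\gamma_0$ with $|\tr\Ad\gamma_0|>1$, and it contains a finitely generated full subgroup.
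\end{lemma}

\begin{proof}
By Burnside's theorem $\Ad\Gamma$ spans $\End(V)$. The trace form is non-degenerate, so if the traces were bounded, $\Gamma$ would be bounded. This gives $\gamma_0$. The closed subfields containing $\tr\Ad\gamma_0$ have bounded finite index in $k$. Choose a finitely generated $\Gamma_1\ni\gamma_0$ in $\Gamma$ for which both the dimension of the Zariski closure and the closed field generated by the traces are maximal. That field is then $k$. The identity component of the Zariski closure is non-trivial and normalized by $\Gamma$, so it is $\bG$.
\end{proof}

\begin{lemma}[Expansion]\label{expansion}
Let $\mu$ be compactly supported, with $\Gamma_\mu$ unbounded and Zariski-dense. There are $\delta>0$ and $N\geq1$ such that
\[
\int\|gw\|^{-\delta}\dd\mu^{*N}(g)\leq\tfrac14\|w\|^{-\delta}
\]
for all non-zero $w\in V$ and, if $G=\SL_d(k)$, for all non-zero $w\in\wedge^ik^d$ with $0<i<d$.
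\end{lemma}

\begin{proof}
In each of these representations $\Gamma_\mu$ is strongly irreducible, unbounded and of determinant one. By Furstenberg's theorem over local fields \cite[Theorem 4.28, Corollary 4.32]{BQbook}, the mean of $N^{-1}\log(\|gw\|/\|w\|)$ under $\mu^{*N}$ converges to a positive number, uniformly in $w$. A Taylor expansion in $\delta$ gives the inequality with some constant less than $1$, as in \cite{EM}. It remains to replace $N$ by a multiple.
\end{proof}

\subsection{Blow-ups and the entropy of boxes}

Let $\nu$ be a probability measure on $X$. For $x\in X$, let $\nu_x$ be the Radon measure on $G$ obtained by lifting $\nu$ through the covering $h\mapsto hx$. Then $\nu_{hx}(B)=\nu_x(Bh)$. If $g\nu=\nu$, then $\nu_{gx}$ is the image of $\nu_x$ under conjugation by $g$.

Let $\cM$ be the space of Radon measures $\theta$ on $V$ with $\theta(L_0)=1$ and $0\in\supp\theta$, with the vague topology. For $x\in\supp\nu$ and $j\geq j_0$, the \emph{blow-up} $\theta_{x,j}\in\cM$ is the normalized image of $\nu_x|_{K_{j_0}}$ under $t^{-j}\ell$.

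For boxes $L'\subseteq L$ and large $j$, we have
\[
\int\frac{\theta_{x,j}(L)}{\theta_{x,j}(L')}\dd\nu(x)\leq[L:L'].
\]
Indeed, put $K=K_j(L)$ and $K'=K_j(L')$. On an orbit $Kx_0$, write $x=hx_0$ with $h$ distributed according to $\nu_{x_0}|_K$, normalized. The ratio is $\nu_{x_0}(K)/\nu_{x_0}(K'h)$, and its mean is at most the number of cosets. By Markov's inequality, the laws of $\theta_{x,j}$ under $\nu$ form a tight family on $\cM$. A \emph{tangent distribution} of $\nu$ is a limit point $\bP$ of the Ces\`aro averages in $j$ of these laws.

For $\theta\in\cM$ and $L'\subseteq L$, let $H_\theta(L'|L)$ be the entropy of the normalized restriction of $\theta$ to $L$, with respect to the cosets of $L'$. It is a continuous function of $\theta$, bounded by $\log[L:L']$. Since $K_j(L)$ acts freely at any given point once $j$ is large, \eqref{chart} gives
\[
\int H_{\theta_{x,j}}(L'|L)\dd\nu(x)=H_\nu\bigl(\cQ_j(L')\,|\,\cQ_j(L)\bigr)+o(1).
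\]
By the chain rule for the right-hand side, there is a unique function $F$ on boxes of $V$ such that $F(L_0)=0$ and
\[
F(L')-F(L)=\int H_\theta(L'|L)\dd\bP(\theta)\qquad\text{whenever }L'\subseteq L.
\]
We call $D=F(tL_0)$ the \emph{dimension} of $\bP$. It is the limit of $J^{-1}H_\nu(\cQ_J|\cQ_{j_0})$ along the subsequence defining $\bP$. Ces\`aro averages are insensitive to a shift of $j$, and $F$ is monotone. Hence
\begin{equation}\label{scale}
F(tL)=F(L)+D,\qquad |F(L')-F(L)|\leq cD\ \text{ if }\ t^cL\subseteq L'\subseteq t^{-c}L.
\end{equation}
Moreover $F$ is \emph{submodular}:
\begin{equation}\label{submod}
F(L)+F(L')\geq F(L+L')+F(L\cap L').
\end{equation}
Indeed, the difference of the two sides is the $\bP$-mean of the mutual information of $v\bmod L$ and $v\bmod L'$, where $v$ is distributed according to $\theta|_{L+L'}$, normalized.

\begin{lemma}[Entropy balance]\label{balance}
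Suppose that $\int\log\|g\|\dd\mu<\infty$ and $\nu$ is $\mu$-stationary. Let $I\geq0$ be the $\mu$-mean of the relative entropy of $g\nu$ with respect to $\nu$. Then $I<\infty$, and for every box $L$,
\[
\int F(g^{-1}L)\dd\mu(g)=F(L)-I.
\]
In particular, if $g\nu=\nu$, then $F(gL)=F(L)$ for all $L$.
\end{lemma}

\begin{proof}
Let $K=K_j(L)$ and $K^g=g^{-1}Kg$. The group $K$ lies between two congruence subgroups whose levels differ by $O_L(1)$. So the indices of $K\cap K^g$ in $K$ and in $K^g$ are at most $(q\|g\|)^{O_L(1)}$, uniformly in $j$. Therefore $\log(\nu(K^gx)/\nu(Kx))$ is $\mu\otimes\nu$-integrable, and its $\nu$-integral
\[
c_j(g)=H_\nu(\cQ_{K\cap K^g}|\cQ_{K^g})-H_\nu(\cQ_{K\cap K^g}|\cQ_K)
\]
is $O_L(1+\log\|g\|)$. For fixed $g$, by \eqref{chart}, the Ces\`aro averages of $c_j(g)$ tend to $F(L)-F(g^{-1}L)$ along the subsequence defining $\bP$.

Let $I_j$ be the $\mu$-mean of the relative entropy of $g\nu$ with respect to $\nu$ on the partition $\cQ_K$. It is the $\mu\otimes\nu$-integral of
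\[
\log\frac{(g\nu)(Kgx)}{\nu(Kgx)}=\log\frac{\nu(K^gx)}{\nu(Kx)}+f(gx)-f(x),\qquad f(x)=-\log\nu(Kx)\geq0.
\]
The left-hand side has an integrable negative part, hence so does $f(gx)-f(x)$. By stationarity, $f(gx)$ and $f(x)$ have the same law. Truncating $f$ and using monotone convergence, we see that the positive and negative parts of $f(gx)-f(x)$ have the same integral. Thus $I_j=\int c_j\dd\mu$. As $j\to\infty$, $I_j$ increases to $I$, and dominated convergence gives the formula. For the last assertion, take $\mu=\delta_g$.
\end{proof}

\section{Multislicing and stiffness}\label{s-dummy}\label{sec-stiff}

In this section $\mu$ is as in Theorem \ref{thC}, $\nu$ is $\mu$-stationary, and $F$ comes from a tangent distribution of $\nu$. We show that distorting a box cannot lower its entropy at a linear rate.

\begin{proposition}\label{subcritical}
For every $\eps>0$ there is $C_\eps$ such that $F(gL_0)\geq-\eps\log\|g\|-C_\eps$ for all $g\in G$.
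\end{proposition}

For a box $L$, a subspace $W\subseteq V$ and $m\geq0$, define the slab
\[
L[W,m]=t^mL+(W\cap L).
\]
Then $F(L_0[W,m])$ is the mean entropy, at scale $q^{-m}$, of the projection of $\theta|_{L_0}$ to $V/W$.

\begin{lemma}[Multislicing]\label{multislicing}
Let $e_1,\dots,e_n$ be an $\cO$-basis of $L_0$, and let $W_i$ be the span of $e_{i+1},\dots,e_n$. For integers $a_1\geq\dots\geq a_n$,
\[
F\Bigl(\bigoplus_it^{a_i}\cO e_i\Bigr)\geq a_nD+\sum_{i<n}F\bigl(L_0[W_i,a_i-a_{i+1}]\bigr).
\]
\end{lemma}

\begin{proof}
Let $B_i=\bigoplus_lt^{\min(a_l,a_i)}\cO e_l$. Then $B_1$ is the given box, and $B_n=t^{a_n}L_0$. We have
\[
B_i+t^{a_{i+1}}L_0=B_{i+1},\qquad B_i\cap t^{a_{i+1}}L_0=t^{a_{i+1}}L_0[W_i,a_i-a_{i+1}].
\]
By \eqref{submod} and \eqref{scale}, $F(B_i)-F(B_{i+1})\geq F(L_0[W_i,a_i-a_{i+1}])$. Sum over $i$.
\end{proof}

\begin{lemma}[Projections]\label{projections}
For every $\eps>0$ there is $C_\eps$ such that, for all $W$ and $m$,
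\[
F(L_0[W,m])\geq m\Bigl(\frac{\codim W}{n}D-\eps\Bigr)-C_\eps.
\]
\end{lemma}

\begin{proof}
Put $M_m=L_0[W,m]$. For $m\geq1$, the boxes $M_{m+1}$ and $tM_{m-1}$ have sum $M_m$ and intersection $tM_m$. So $m\mapsto F(M_m)$ is convex, and $F(M_m)/m$ increases to a limit $r(W)\in[0,D]$. Each $F(M_m)$ is a locally constant function of $W$. Hence $r$ is lower semicontinuous on the compact space of all subspaces.

By \eqref{scale}, $r(W)=\lim F(L[W,m])/m$ for every box $L$. Given $W$ and $W'$, take for $L$ the $\cO$-span of a basis adapted to both. Then \eqref{submod} yields
\[
r(W)+r(W')\geq r(W+W')+r(W\cap W').
\]
Next, apply Lemma \ref{balance} to $L_0[W,m]$ and divide by $m$. We have $g^{-1}(L_0[W,m])=(g^{-1}L_0)[g^{-1}W,m]$, so dominated convergence gives
\[
r(W)=\int r(g^{-1}W)\dd\mu(g).
\]

The function $\varphi(W)=r(W)-D\codim(W)/n$ shares these three properties, and it vanishes at $0$ and at $V$. By semicontinuity it has a minimum. By submodularity, a sum of minimizers is a minimizer, so there is a largest one, $W_*$. By the mean value property, $g^{-1}W_*$ is a minimizer for $\mu$-almost every $g$, and therefore equals $W_*$. Irreducibility forces $W_*\in\{0,V\}$. Hence $\varphi\geq0$.

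The open sets $\{W:F(L_0[W,m])/m>D\codim(W)/n-\eps\}$ thus increase with $m$ and cover a compact space. One of them is everything. For smaller $m$, use $F(L_0[W,m])\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subcritical}]
By the elementary divisor theorem, $gL_0$ has the form considered in Lemma \ref{multislicing}, with $\sum a_i=0$ and $a_1-a_n=O(1+\log\|g\|)$. Since $na_n+\sum_{i<n}i(a_i-a_{i+1})=\sum a_i=0$, the two lemmas give $F(gL_0)\geq-\eps(a_1-a_n)-nC_\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Iterating Lemma \ref{balance} and applying Proposition \ref{subcritical}, we get
\[
-NI=\int F(g^{-1}L_0)\dd\mu^{*N}(g)\geq-\eps N\int\log\|g^{-1}\|\dd\mu(g)-C_\eps.
\]
Let $N\to\infty$ and then $\eps\to0$. We obtain $I=0$, so $g\nu=\nu$ for $\mu$-almost every $g$. The stabilizer of $\nu$ is closed, so it contains $\Gamma_\mu$.
\end{proof}

\section{Positive dimension}\label{sec-pos}

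\begin{proposition}[Positive dimension]\label{positive}
Let $\nu$ be non-atomic and invariant under a full subgroup $\Gamma$. Then every tangent distribution of $\nu$ has dimension $D>0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{fg} and \ref{expansion}, there is a symmetric, finitely supported probability measure $\mu_0$ on $\Gamma$ such that
\begin{equation}\label{ldp}
\mu_0^{*N}\{g:\|gv\|\leq\|v\|\}\leq4^{-N}\qquad(v\neq0,\ N\geq1).
\end{equation}
Choose $A\geq1$ such that $gK_{j+A}g^{-1}\subseteq K_j$ for $g\in\supp\mu_0$ and $j\geq j_0$.

Consider the measure $\sigma=\int\delta_x\otimes\nu_x\dd\nu(x)$ on $X\times G$. It is invariant under $(x,h)\mapsto(gx,ghg^{-1})$ for $g\in\Gamma$, and it gives no mass to $X\times\{1\}$. Let $\Omega$ be a finite union of $K_{j_0}$-orbits of positive measure, with $\nu(\Omega)\geq9/10$. Then $C=\sigma(\Omega\times K_{j_0})$ is finite. By invariance of $\nu$ and Markov's inequality, the set
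\[
\Omega_N=\bigl\{x:\mu_0^{*N}\{g:gx\in\Omega\}\geq3/4\bigr\}
\]
has measure at least $6/10$.

Let $j=j_0+AN$, $x\in\Omega_N$ and $h\in K_j\smallsetminus\{1\}$. With $\mu_0^{*N}$-probability at least $1/2$, we have both $gx\in\Omega$ and $\|g\ell(h)\|\geq\|\ell(h)\|$. In that case $(x',h')=(gx,ghg^{-1})$ lies in $\Omega\times K_{j_0}$, and $g^{-1}$ does not expand $\ell(h')$. The invariance of $\sigma$, the symmetry of $\mu_0$ and \eqref{ldp} therefore give
\[
\tfrac12\sigma(\Omega_N\times K_j)\leq\int\sigma\bigl\{(x',h')\in\Omega\times K_{j_0}:\|g^{-1}\ell(h')\|\leq\|\ell(h')\|\bigr\}\dd\mu_0^{*N}(g)\leq C4^{-N}.
\]
As $\nu(K_jx)\leq\nu_x(K_j)$, it follows that $\nu(K_jx)\leq20C4^{-N}$ on a subset of $\Omega$ of measure at least $4/10$. On $\Omega$, the function $\nu(K_{j_0}x)$ is bounded below. Hence
\[
H_\nu(\cQ_j|\cQ_{j_0})=\int\log\frac{\nu(K_{j_0}x)}{\nu(K_jx)}\dd\nu(x)\geq\tfrac4{10}N\log4-O(1).
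\]
The left-hand side is monotone in $j$, so $D>0$.
\end{proof}

\section{Dimensional bootstrap}\label{sec-boot}

This section shows that a blow-up has no intermediate dimension. Let $m_V\in\cM$ be the Haar measure of $V$.

\begin{proposition}[Dichotomy for blow-ups]\label{dichotomy}
Let $\nu$ be invariant under a full subgroup $\Gamma$. Then every tangent distribution $\bP$ of $\nu$ is carried by $\{\delta_0,m_V\}$.
\end{proposition}

By Lemma \ref{fg}, we may assume in this section that $\Gamma$ is countable. By Lemma \ref{balance}, $F$ is $\Gamma$-invariant.

\subsection{Splittings}

Call a decomposition $V=E\oplus Z$ a \emph{splitting} if $\bP$-almost every $\theta$ is the product of a measure on $E$ and a measure on $Z$. By the description of the defect in \eqref{submod}, this holds if and only if
\begin{equation}\label{split}
F(A'\oplus B)-F(A\oplus B)=F(A'\oplus B')-F(A\oplus B')
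\end{equation}
for all boxes $A'\subseteq A$ in $E$ and $B'\subseteq B$ in $Z$. The set of splittings is therefore $\Gamma$-invariant. It is also closed in the space of decompositions. Indeed, a nearby decomposition is the image of $(E,Z)$ by a linear map close to the identity, and such a map preserves the four boxes in \eqref{split}. We write $\pi_{E,Z}$ for the projection onto $E$ along $Z$.

For $g\in G$, let $E_g$ be the sum of the generalized eigenspaces of $\Ad g$ for the eigenvalues of maximal absolute value, and let $Z_g$ be the sum of the others. Both are defined over $k$. Suppose $E_g\neq V$. After replacing $g$ by a power, the maximal absolute value is $q^s$ for an integer $s\geq1$. The map
\begin{equation}\label{def-a}
a=t^s\Ad(g)
\end{equation}
then generates a relatively compact group on $E_g$, while $a^i\to0$ on $Z_g$.

\begin{lemma}[Product structure]\label{product}
If $g\in\Gamma$ and $E_g\neq V$, then $(E_g,Z_g)$ is a splitting.
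\end{lemma}

\begin{proof}
Fix $A'\subseteq A$, and let $\psi(B)$ be the left-hand side of \eqref{split}. By \eqref{submod}, $\psi(B')\leq\psi(B)$ if $B'\subseteq B$. Some positive power $a^N$ preserves $A$ and $A'$. Since $F(aL)=F(L)+sD$ for every $L$, we get $\psi(a^NB)=\psi(B)$. For any two boxes $B_1,B_2\subseteq Z_g$, we have $a^{Ni}B_1\subseteq B_2$ for large $i$, whence $\psi(B_1)\leq\psi(B_2)$. So $\psi$ is constant.
\end{proof}

Fix $g\in\Gamma$ with $r=\dim E_g$ minimal. By Lemma \ref{fg}, $r<n$. Write $E=E_g$, $Z=Z_g$, $\pi=\pi_{E,Z}$, and let $a$ be as in \eqref{def-a}. Call $\gamma\in\Gamma$ \emph{generic} if $E\oplus\gamma Z=\gamma E\oplus Z=V$. This is a Zariski-open condition satisfied by the identity, so generic elements are Zariski-dense in $G$.

\begin{lemma}\label{pingpong}
If $\gamma$ is generic, then $(E,\gamma Z)$ is a splitting.
\end{lemma}

\begin{proof}
Let $i\to\infty$ along a sequence for which $a^i\to\pi$, and put $g_i=g^i\gamma g^i\gamma^{-1}$. Then $t^{2si}\Ad(g_i)$ converges to $\pi\circ\pi_{\gamma E,\gamma Z}$. This map vanishes on $\gamma Z$ and restricts to an automorphism of $E$. By Hensel's lemma, for large $i$ there is an $\Ad(g_i)$-invariant decomposition $(E_i,Z_i)$, converging to $(E,\gamma Z)$, such that the eigenvalues on $Z_i$ are smaller in absolute value than those on $E_i$. Thus $E_{g_i}\subseteq E_i$. By minimality of $r$, $(E_i,Z_i)=(E_{g_i},Z_{g_i})$. Now use Lemma \ref{product} and the closedness of the set of splittings.
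\end{proof}

For $\theta\in\cM$, let $S_\theta\subseteq V$ be the closed group of translations preserving $\theta$. Every translation has order dividing $p$. So a translation which multiplies a non-zero Radon measure by a constant must preserve it.

\begin{lemma}[Two splittings give invariance]\label{two}
Suppose $\theta\in\cM$ is a product measure for a decomposition $(E,Z)$. Then $\pi_{E,Z}(S_\theta)\subseteq S_\theta$. If $\theta$ is also a product measure for $(E,Z')$, then
\[
(\pi_{E,Z}-\pi_{E,Z'})(\supp\theta)\subseteq S_\theta.
\]
\end{lemma}

\begin{proof}
Write $\theta=\alpha\otimes\beta$ on $E\oplus Z$. A translation preserving $\theta$ multiplies each factor by a constant, so it preserves each factor. This proves the first claim.

Let $\tau:Z\to E$ be the linear map with graph $Z'$, so that $\pi_{E,Z'}(e+z)=e-\tau z$. By assumption, the image of $\theta$ under $(e,z)\mapsto(e-\tau z,z)$ is a product $\alpha'\otimes\beta'$. Let $\phi,\phi_0\in C_c(E)$ with $\alpha'(\phi_0)=1$. Comparing the two expressions for this image gives
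\[
\int\phi(e-\tau z)\dd\alpha(e)=\alpha'(\phi)\int\phi_0(e-\tau z)\dd\alpha(e)
\]
for $\beta$-almost every $z$, and then for all $z\in\supp\beta$ by continuity. So the translates of $\alpha$ by $-\tau z$, for $z\in\supp\beta$, are all proportional to $\alpha'$. As $0\in\supp\beta$, they are proportional to $\alpha$, hence equal to it. Thus $\tau z\in S_\theta$.
\end{proof}

\subsection{The ring generated by the projections}

Let $\cR\subseteq\End(V)$ be the closed unital subring generated by the projections attached to all splittings. It is normalized by $\Ad\Gamma$. We stress that it is not defined as a $k$-algebra. The next lemma is the only place where the condition on traces is needed.

\begin{lemma}\label{ring}
We have $\cR=\End(V)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\cR$ spans $\End(V)$ over $k$.} Work over an algebraic closure, and let $\mathcal A$ be the span of $\cR$. It is a non-scalar algebra normalized by $\bG$. Its radical maps $V$ onto a proper $\bG$-submodule, so the radical is zero. The connected group $\bG$ preserves each isotypic component of $V$, so there is only one. Thus $V=V_1\otimes V_2$ and $\mathcal A=\End(V_1)$, with $\dim V_1>1$.

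The group $\bG$ acts projectively on $V_1$ and $V_2$. As it is simply connected, these actions lift to irreducible representations with tensor product $V$. If $\dim V_2>1$, the highest root is a sum of two non-zero dominant weights. This happens only in type $A_l$, where it is $\omega_1+\omega_l$, and in type $C_l$, where it is $2\omega_1$. We would get $n=(l+1)^2$ or $n=4l^2$ respectively, which is false. So $\mathcal A=\End(V)$.

\emph{Step 2: $k_0=\cR\cap k$ is unbounded and not discrete.} Choose a generic $\gamma$ with $\gamma Z\neq Z$. By Lemma \ref{pingpong}, $Y=\pi-\pi_{E,\gamma Z}$ is a non-zero element of $\cR$. It kills $E$ and takes values in $E$. The elements $a^iYa^{-i}$ of $\cR$ therefore tend to infinity as $i\to+\infty$, and to $0$ as $i\to-\infty$.

By the theorem of Formanek and Razmyslov \cite[\S1.4]{Row}, there is a multilinear non-commutative polynomial with integer coefficients whose values on $\End(V)$ are scalar and not all zero. By Step 1, we can fix all its arguments but one in $\cR$, so as to get a non-zero linear form $\phi$ on $\End(V)$ with $\phi(\cR)\subseteq k_0$. Again by Step 1, the forms $Y'\mapsto\phi(RY'R')$, with $R,R'\in\cR$, have no common non-trivial zero. So the maximum of the absolute values of finitely many of them is a norm on $\End(V)$. On $\cR$, this norm takes its values in $|k_0|$. Applying it to $a^iYa^{-i}$ proves the claim.

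\emph{Step 3: $k_0$ is a subfield of finite index.} Take $b\in k_0$ with $0<|b|<1$. The closed ring $k_0$ contains $\F_p[[b]]$, and $k$ has finite dimension over $k_1=\F_p((b))$. Multiplying large elements of $k_0$ by suitable powers of $b$ and passing to a limit, we find $y\neq0$ with $k_1y\subseteq k_0$. So the largest $k_1$-subspace $\mathfrak a$ of $k_0$ is a non-zero ideal. Multiplication by $y$ is injective on $\mathfrak a$, hence bijective, so $1\in\mathfrak a$. Thus $k_0=\mathfrak a$ is a finite-dimensional domain over $k_1$, that is, a field.

\emph{Step 4: $k_0=k$.} By Step 1, the finite-dimensional $k_0$-algebra $\cR$ is prime with center $k_0$. So it is central simple, and $\cR\otimes_{k_0}k=\End(V)$. In particular $\tr(\cR)\subseteq k_0$. By the Skolem--Noether theorem, $\Ad\Gamma\subseteq k^\times\cR^\times$, and hence $\Ad[\Gamma,\Gamma]\subseteq\cR^\times$.

Let $\mathbf H$ be the Zariski closure of $\Ad[\Gamma,\Gamma]$ in the $k_0$-group $\GL_1(\cR)$. Over $k$ it becomes $\Ad\bG$. It preserves the Lie bracket, so its scheme-theoretic intersection with the scalars is trivial. Hence $\mathbf H\to\mathrm{PGL}_1(\cR)$ is a closed immersion defined over $k_0$. For $\gamma\in\Gamma$, the point $\Ad\gamma\in\mathbf H(k)$ has a $k_0$-rational image, so it lies in $\mathbf H(k_0)\subseteq\cR$. Therefore $\tr\Ad\gamma\in k_0$. Since $\Gamma$ is full, $k_0=k$, and Step 1 concludes the proof.
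\end{proof}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Apply the first part of Lemma \ref{two} to a countable dense set of splittings. Almost surely, the closed group $S_\theta$ is stable under $\cR$. By Lemma \ref{ring}, it is $0$ or $V$. If $S_\theta=V$, then $\theta=m_V$.

Suppose $S_\theta=0$, and let $v\in\supp\theta$. By Lemmas \ref{pingpong} and \ref{two}, $\pi v=\pi_{E,\gamma Z}v$ for every generic $\gamma$. In other words, $v-\pi v\in\gamma Z$. By Zariski density, $v-\pi v$ lies in $\bigcap_{h\in G}hZ$, which is zero by irreducibility. So $v\in E$. The same argument applies to each conjugate of $g$ in $\Gamma$, and gives $v\in\bigcap_{\gamma\in\Gamma}\gamma E=0$. Hence $\theta=\delta_0$.
\end{proof}

\section{From high dimension to the Haar measure}\label{sec-haar}

Proposition \ref{dichotomy} still allows the two types of blow-up to alternate as the scale varies. We exclude this by using one element of $\Gamma$ to bring small scales back to a fixed scale.

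\begin{proposition}\label{haar}
Let $\nu$ be non-atomic, and invariant and ergodic under a full subgroup $\Gamma$. Then $\nu$ is $G$-invariant.
\end{proposition}

\begin{proof}
Take $g\in\Gamma$ with $E=E_g\neq V$, and let $s,a$ be as in \eqref{def-a}. Put $r=\dim E$. Choose boxes $A\subseteq E$ and $B\subseteq Z_g$ with $aA=A$ and $aB\subseteq B$. Set $L=A\oplus B$, $L'=tA\oplus B$, and
\[
f_l(x)=r^{-1}H_{\theta_{x,l}}(L'|L)\in[0,1].
\]

\emph{Step 1: consequences of the dichotomy.} For sequences of functions on $X$, write $u_l\approx u_l'$ if the Ces\`aro averages of $\|u_l-u_l'\|_{L^1(\nu)}$ tend to zero. Proposition \ref{dichotomy} applies to every tangent distribution. So $\Phi(\theta_{x,l})\approx\Phi'(\theta_{x,l})$ whenever $\Phi,\Phi'$ are bounded continuous functions on $\cM$ which agree at $\delta_0$ and at $m_V$. For $\gamma\in\Gamma$ and large $l$,
\[
f_{l+1}(x)=r^{-1}H_{\theta_{x,l}}(tL'|tL),\qquad f_l(\gamma x)=r^{-1}H_{\theta_{x,l}}(\gamma^{-1}L'|\gamma^{-1}L).
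\]
All these functions of the blow-up equal $0$ at $\delta_0$ and $1$ at $m_V$. Hence
\begin{equation}\label{approx}
f_l\approx f_l^2,\qquad f_l\approx f_{l+1},\qquad f_l\approx f_l\circ\gamma.
\end{equation}
Moreover, along a subsequence defining a tangent distribution $\bP$, the averages of $\int f_l\dd\nu$ tend to $\bP\{m_V\}=D/n$. This is positive by Proposition \ref{positive}.

\emph{Step 2: returning to a fixed scale.} Choose $j_1$ so large that the first identity in \eqref{chart} holds for $L'\subseteq L$ and all $j\geq j_1$, and that $g\Psi(v)g^{-1}=\Psi(gv)$ on $t^{j_1}L$. Fix $j\geq j_1$. Conjugating $i$ times by $g$, we get
\[
C_i:=g^iK_{j+si}(L)g^{-i}=\Psi\bigl(t^j(A\oplus a^iB)\bigr).
\]
These compact open subgroups decrease to $U_j=\Psi(t^jA)$, which is therefore a compact group. The same conjugation maps the cosets of $K_{j+si}(L')$ in $K_{j+si}(L)$ to the intersections of $C_i$ with the $q^r$ cosets of $K_j(L')$ in $C_0$. Let $r\eta_i(x)$ be the entropy of $\nu_x|_{C_i}$, normalized, with respect to these cosets. Since $\nu$ is $g$-invariant,
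\[
f_{j+si}=\eta_i\circ g^i.
\]

Fix $x_0\in X$ and consider the lifted measure $\nu_{x_0}$ on $G$. The partitions of $G$ into cosets $C_ih$ increase to the partition into cosets $U_jh$. By martingale convergence, $\eta_i$ tends in $L^1(\nu)$ to a function $\eta$. Here $r\eta(hx_0)$ is the entropy of the conditional measure of $\nu_{x_0}$ on $U_jh$, with respect to its $q^r$ cosets of $U_{j+1}=U_j\cap K_j(L')$. Thus
\begin{equation}\label{leaf}
\|f_{j+si}-\eta\circ g^i\|_{L^1(\nu)}\longrightarrow0.
\end{equation}

\emph{Step 3: $\eta=1$.} By \eqref{leaf}, $\|\eta\circ g-\eta\|_{L^1}=\|f_{j+si+s}-f_{j+si}\|_{L^1}+o(1)$. Averaging over $i$ and using \eqref{approx}, we get $\eta\circ g=\eta$. Then \eqref{leaf} and \eqref{approx} give $f_l\approx\eta$. Using \eqref{approx} once more, $\eta^2=\eta$ and $\eta\circ\gamma=\eta$ for every $\gamma\in\Gamma$. By ergodicity, $\eta$ is the constant $0$ or the constant $1$. Its integral is $D/n>0$, so $\eta=1$.

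\emph{Step 4: conclusion.} We have shown, for every $j\geq j_1$, that the conditional measures of $\nu_{x_0}$ on the cosets $U_jh$ give equal mass to their cosets of $U_{j+1}$. The conditional measures on the cosets of $U_{j_1}$ are therefore Haar measures, and $\nu$ is $U_{j_1}$-invariant.

The stabilizer of $\nu$ thus contains $\Psi(v)$ for all small $v\in\gamma E$, for each $\gamma\in\Gamma$. The spaces $\gamma E$ span $V$. Choose a basis $v_1,\dots,v_n$ of $V$ in their union. By the inverse function theorem, the products $\Psi(c_1v_1)\cdots\Psi(c_nv_n)$, with $c_i\in k$ small, fill a neighborhood of the identity. So the stabilizer is open. It is also unbounded, as it contains $\Gamma$. For $\bG$ simply connected, almost simple and isotropic, every proper open subgroup of $G$ is bounded. This is a theorem of Tits \cite{Pr}, combined with the solution of the Kneser--Tits problem over local fields \cite[I.2.3.1]{Ma}. Hence the stabilizer is $G$.
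\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $\nu$ be an ergodic stationary measure. By Theorem \ref{thC}, it is $\Gamma_\mu$-invariant, and it is then $\Gamma_\mu$-ergodic. If it has atoms, those of maximal mass form a finite invariant set, so $\nu$ is uniform on one finite orbit. Otherwise Proposition \ref{haar} applies.
\end{proof}

\section{Equidistribution of orbits}\label{sec-equi}

Let $X$ be as in Theorem \ref{thB}, and let $\mu$ be compactly supported with $\Gamma_\mu$ full. To apply Theorem \ref{thA}, we must keep the walk away from infinity and from finite orbits. We follow the method of Eskin--Margulis \cite{EM} and Benoist--Quint \cite{BQ3}. Let $N,\delta$ be given by Lemma \ref{expansion}, and set $Pu(x)=\int u(gx)\dd\mu^{*N}(g)$.

\begin{lemma}\label{countable}
There are at most countably many finite $\Gamma_\mu$-orbits.
\end{lemma}

\begin{proof}
Let $\Gamma_1\subseteq\Gamma_\mu$ be finitely generated and full. A point with finite orbit is fixed by one of the countably many finite index subgroups $\Gamma_2$ of $\Gamma_1$. Suppose that $x$ and $hx$ are fixed by $\Gamma_2$. For $\gamma$ in a finite generating set of $\Gamma_2$, the element $h^{-1}\gamma h\gamma^{-1}$ fixes $x$. If $h$ is close enough to $1$, this element is trivial by discreteness. Then $\ell(h)$ is fixed by $\Gamma_2$, so $\ell(h)=0$ and $h=1$. The fixed points of $\Gamma_2$ are thus isolated.
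\end{proof}

\begin{lemma}\label{drift}
The inequality $Pu\leq\frac12u+C$ holds, for some constant $C=C(u)$, for
\begin{itemize}
\item[(a)] a proper continuous function $u:X\to[0,\infty)$;
\item[(b)] for each finite orbit $Y$, a continuous function $u:X\to[0,\infty]$ with $u^{-1}(\infty)=Y$.
\end{itemize}
\end{lemma}

\begin{proof}
For (b), choose $j$ such that $(h,y)\mapsto hy$ is injective on $K_j\times Y$. Set $u(hy)=\|\ell(h)\|^{-\delta}$ on $K_jY$, and $u=0$ elsewhere. Close enough to $Y$, Lemma \ref{expansion} gives $Pu\leq u/4$. Outside a neighborhood of $Y$, the function $Pu$ is bounded, because $\mu$ has compact support and $Y$ is invariant.

Part (a) is trivial if $X$ is compact. Otherwise, view $x$ as an $\F_q[T]$-lattice in $k^d$. For a submodule $\Delta$, let $|\Delta|$ be the norm of the wedge product of a basis. Let $\alpha_i(x)$ be the maximum of $|\Delta|^{-1}$ over the submodules of rank $i$, so that $\alpha_0=\alpha_d=1$. Let $M$ bound the norms of $g^{\pm1}$ on all exterior powers, for $g\in\supp\mu^{*N}$.

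Fix $0<i<d$, and let $\Delta$ attain $\alpha_i(x)$. If every other primitive submodule $\Delta'$ of rank $i$ has $|\Delta'|>M^2|\Delta|$, then $\alpha_i(gx)=|g\Delta|^{-1}$, so $P\alpha_i^\delta(x)\leq\alpha_i^\delta(x)/4$. If not, the inequality $|\Delta\cap\Delta'|\,|\Delta+\Delta'|\leq|\Delta|\,|\Delta'|$ gives $\alpha_i^2\leq M^2\alpha_{i-j}\alpha_{i+j}$ at $x$, for some $j\geq1$. Then $P\alpha_i^\delta\leq M^{2\delta}(\alpha_{i-j}\alpha_{i+j})^{\delta/2}$ at $x$.

Put $\beta_i=\eps^{i(d-i)}\alpha_i^\delta$ with $0<\eps<1$, and $u=\sum_{i=0}^d\beta_i$. We have
\[
\eps^{i(d-i)}(\alpha_{i-j}\alpha_{i+j})^{\delta/2}=\eps^{j^2}(\beta_{i-j}\beta_{i+j})^{1/2}\leq\eps u.
\]
Hence $Pu\leq(\frac14+dM^{2\delta}\eps)u+2$, and we take $\eps$ small. The function $u$ is proper by Mahler's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Theorem \ref{thA}, Lemma \ref{countable} and the ergodic decomposition, a stationary probability measure which gives no mass to any finite orbit is $m_X$.

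\emph{Proof of} (iii). Write $x_i=g_i\cdots g_1x$. Let $u$ be one of the functions of Lemma \ref{drift}, and $w=\sqrt u$. As $x$ lies on no finite orbit, the expectations of $u(x_i)$ are bounded. The variables $w(x_{i+N})-Pw(x_i)$ are thus bounded in $L^2$, and they are martingale differences along each residue class modulo $N$. So their averages tend to zero almost surely. Since $Pw\leq w/\sqrt2+\sqrt C$, it follows that almost surely
\[
\limsup_{M\to\infty}\frac1M\sum_{i=1}^Mw(x_i)<\infty.
\]
Only countably many functions $u$ are involved. Hence, almost surely, every limit of the empirical measures is a probability measure giving no mass to any finite orbit. The martingale law of large numbers also applies to $\phi(x_{i+1})-\int\phi(gx_i)\dd\mu(g)$, for $\phi$ in a countable dense subset of $C_c(X)$. It shows that every such limit is stationary. So the limit is $m_X$.

\emph{Proof of} (ii). Let $\Gamma_1\subseteq\Gamma$ be finitely generated and full, and let $\mu$ be uniform on a finite generating set of $\Gamma_1$. Let $\nu_i$ be the uniform measures on the given orbits. A fixed finite $\Gamma_1$-orbit meets the support of at most one $\nu_i$. So each function $u$ of Lemma \ref{drift} is $\nu_i$-integrable for large $i$, and invariance gives $\int u\dd\nu_i\leq2C$. Every limit of $(\nu_i)$ is then an invariant probability measure giving no mass to any finite $\Gamma_1$-orbit. It equals $m_X$.

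\emph{Proof of} (i). An infinite closed $\Gamma$-invariant set contains either an infinite $\Gamma_1$-orbit or infinitely many finite ones. By (iii) or (ii), applied to $\Gamma_1$, it contains $\supp m_X=X$.
\end{proof}

\end{document}
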